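\documentclass[11pt]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
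\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\lis}{\mathrm{lis}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\cInd}{c\text{-}\mathrm{Ind}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\renewcommand{\thechapter}{\Roman{chapter}}
\renewcommand{\thesection}{\thechapter.\arabic{section}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The spectral action at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

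\begin{document}

\begin{abstract}
Fargues and Scholze constructed an action of the perfect complexes on the stack of $L$-parameters on the $\ell$-adic sheaves on $\Bun_G$. With integral coefficients, they assume that $\ell$ does not divide the order of $\pi_0Z(G)$. We construct the action for all $G$ and all $\ell\neq p$, by descent in the variable $G$. As applications, we define the map from the integral spectral Bernstein center to the Bernstein center at all primes, and we reduce the categorical local Langlands conjecture to groups with connected center. We also show that at the excluded primes an action of Hecke operators on an abstract category need not extend to a spectral action.
\end{abstract}

\maketitle
\tableofcontents

\chapter{Introduction}

\section{The spectral action}

Let $E$ be a nonarchimedean local field with residue field $\F_q$ of characteristic $p$, let $G$ be a reductive group over $E$, and let $\ell\neq p$ be a prime. Our coefficient ring $\Lambda$ is one of $\OO_L$, $L$ and $\overline\F_\ell$, where $L$ is algebraic over $\Q_\ell(\sqrt q)$. The geometrization of the local Langlands correspondence \cite{FS} relates the category
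\[
\cC_G=\cD_\lis(\Bun_G,\Lambda),
\]
which contains the derived category of smooth representations of $G(E)$, to the stack of $L$-parameters
\[
\Par_G=Z^1(W_E,\hat G)_\Lambda/\hat G .
\]
The two sides are linked by the Hecke operators. The main theorem \cite[Theorem X.0.1]{FS} assembles these into an action of $\Perf(\Par_G)$ on the compact objects $\cC_G^\omega$. Unless $\ell$ is invertible in $\Lambda$, it requires that $\ell$ not divide the order of $\pi_0Z(G)$, which is also the order of $\pi_1(\hat G)_{\mathrm{tor}}$. This leaves out $\mathrm{Sp}_{2n}$ at $\ell=2$, and $\SL_n$ at the primes dividing $n$. The restriction persists in recent work such as \cite{DE} and \cite{Zou26}. We remove it.

\begin{theorem}\label{thm:main}
For every $G$ and every $\ell\neq p$, there is a compactly supported $\Lambda$-linear action of $\Perf(\Par_G)$ on $\cC_G^\omega$ with the following properties.
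\begin{enumerate}
\item[(i)] It induces the Hecke action.
\item[(ii)] If $G\to G'$ induces an isomorphism of adjoint groups, then pullback $\cC_{G'}\to\cC_G$ is linear over $\Perf(\Par_G)\to\Perf(\Par_{G'})$, coherently for compositions.
\end{enumerate}
These properties determine the actions, for varying $G$, up to contractible choice. Where the action of \cite{FS} is defined, the two agree.
\end{theorem}

The precise form of (ii) and of the uniqueness is Theorem~\ref{thm:precise}. We stress that the proof in \cite{FS} applies to any category with Hecke operators, and that in this generality the result is false at the new primes (Theorem~\ref{thm:sharp}). So some further geometry has to enter.

We use the following. Embed $G$ into a group $G'$ with connected center, with quotient a torus $D$. Then $\Bun_G$ is a fibre of $\Bun_{G'}\to\Bun_D$, and we prove that
\[
\cC_G\cong\colim_{n\in\Delta^\op}\cC_{G'\times D^n}.
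\]
All groups on the right have connected center, so they have spectral actions. It remains to make these actions natural in the group and pass to the colimit.

\section{The Bernstein center}

Write $\mathcal Z^{\mathrm{spec}}(G,\Lambda)=\OO(Z^1(W_E,\hat G)_\Lambda)^{\hat G}$. The next two statements extend \cite[Theorem IX.5.2]{FS} and the first assertion of \cite[Theorem VIII.0.2]{FS} to all primes.

\begin{corollary}\label{cor:center}
For every $G$, every $\ell\neq p$ and every $\Z_\ell[\sqrt q]$-algebra $\Lambda$, the excursion operators extend to a canonical map
\[
\mathcal Z^{\mathrm{spec}}(G,\Lambda)\to\pi_0\End(\mathrm{id}_{\cD_\lis(\Bun_G,\Lambda)})
\]
whose image commutes with Hecke operators. In particular, $\mathcal Z^{\mathrm{spec}}(G,\Lambda)$ maps to the Bernstein center of $G(E)$ with coefficients in $\Lambda$.
\end{corollary}

\begin{proposition}\label{prop:invariants}
For every $G$ and every $\ell\neq p$, one has $H^i(\hat G,\OO(Z^1(W_E/P,\hat G)))=0$ for $i>0$, and the formation of $\OO(Z^1(W_E/P,\hat G))^{\hat G}$ commutes with any base change from $\Z_\ell$. Here $P$ is any sufficiently small open subgroup of the wild inertia, normal in $W_E$.
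\end{proposition}

On the other hand, the presentation of the invariants by excursion operators does need the hypothesis on $\ell$.

\begin{theorem}\label{thm:sharp}
Let $G$ be split, assume $q\equiv1$ modulo $2|\pi_0Z(G)|$, and let $W=\langle\sigma,\tau\mid\sigma^{-1}\tau\sigma=\tau^q\rangle$ be the discretized tame Weil group. The map of $\Z_\ell$-algebras
\[
\Exc(W,\hat G)\to\OO(Z^1(W,\hat G))^{\hat G}
\]
is surjective if and only if $\ell$ does not divide $|\pi_0Z(G)|$. If $\ell$ divides $|\pi_0Z(G)|$, there is an $\OO_L$-linear category with Hecke operators as in \cite[Theorem X.0.2]{FS} that are induced by no action of $\Perf(Z^1(W,\hat G)_{\OO_L}/\hat G)$.
\end{theorem}

\section{The categorical conjecture}

Assume that $G$ is quasisplit. Fix a Borel subgroup with unipotent radical $N$ and a generic character $\psi:N(E)\to\Lambda^\times$. Let $\cW\in\cC_G$ be the extension by zero of $\cInd_{N(E)}^{G(E)}\psi$. Theorem~\ref{thm:main} allows one to state \cite[Conjecture X.3.5]{FS} without inverting $|\pi_0Z(G)|$.

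\begin{conj}\label{conj:cat}
Let $U\subset\Par_G$ be quasicompact, open and closed. Then the component $\cW^U\in\cC_G^U$ of $\cW$ is compact, and the right adjoint $c$ of
\[
\Ind\Perf(U)\to\cC_G^U:M\mapsto M\ast\cW^U
\]
restricts to an equivalence $(\cC_G^U)^\omega\cong\Coh_\Nilp(U)$.
\end{conj}

Here $\Coh_\Nilp$ denotes the bounded coherent complexes with nilpotent singular support. The compactness of $\cW^U$ is not listed in \cite{FS}, but it follows from the rest; see Remark~\ref{rem:compact}.

\begin{theorem}\label{thm:cat}
Let $G\subset G'$ be quasisplit reductive groups with the same derived group, and assume that $Z(G')$ is a torus. Use the same Whittaker datum for both.
\begin{enumerate}
\item[(i)] For all $\ell\neq p$ and all $\Lambda$, Conjecture~\ref{conj:cat} for $G'$ implies Conjecture~\ref{conj:cat} for $G$.
\item[(ii)] If $\Lambda=L$, the converse holds. Hence with such coefficients the conjecture holds for a group if and only if it holds for its derived group.
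\end{enumerate}
\end{theorem}

Every $G$ embeds into such a $G'$. So (i) reduces the conjecture to groups with connected center, which Dillery--Eteve \cite[Section 1.1]{DE} record as an open problem. It also shows that the conjecture as formulated in \cite{FS} already decides what happens at the primes dividing $|\pi_0Z(G)|$.

For $\Lambda=\overline\Q_\ell$, Zou \cite{Zou26} shows that the conjecture passes to quotients by central induced tori. Applying this to a z-extension and using (ii), one sees that the conjecture for simply connected groups implies it for all groups. For $p$-adic $E$ and $\Lambda=\overline\Q_\ell$, Hansen--Mann \cite{HaM} prove the conjecture for $\GL_n$, assuming a compatibility with Eisenstein series. Under their assumption it now follows for $\SL_n$, and for all split groups whose derived group is isogenous to $\SL_n$.

We do not prove the categorical conjecture itself, and we do not know whether (ii) holds with integral coefficients.

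\section{The origin of the ideas}

The construction of spectral actions from Hecke operators is due to Nadler--Yun \cite{NY} and Gaitsgory--Kazhdan--Rozenblyum--Varshavsky \cite{GKRV}. The integral theory of \cite[Chapters VIII, X]{FS} is an input to our proof. Embeddings into groups with connected center are a classical device, see Labesse \cite{Lab} and Kaletha \cite{Kal}, and they are used in \cite[Chapter IX]{FS} to study $L$-parameters. The compatibility of individual Hecke operators with maps $G\to G'$ is in the proof of \cite[Theorem IX.6.1]{FS}.

The role of the center in geometric Langlands was analyzed by Gaitsgory--Raskin \cite{GR}. On the Fargues--Fontaine curve it was studied by Zou \cite{Zou22,Zou26} and by Dillery--Eteve \cite{DE}, under the hypothesis on $\ell$. That this hypothesis is needed for the adjoint quotient $\hat G/\hat G$ is shown in \cite[Section VIII.5]{FS}. Our examples for $L$-parameters use the almost commuting pairs of Borel--Friedman--Morgan \cite{BFM}.

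\section{Notation}

Categories are $\infty$-categories. Colimits and tensor products of large categories are taken in presentable $\Lambda$-linear categories, and $\Hom$ is the mapping complex. We write $\Div^I=(\Div^1)^I$.

The letter $P$ denotes an open subgroup of the wild inertia $P_E$ that is normal in $W_E$ and acts trivially on the dual groups under consideration. Fix a Frobenius lift $\sigma$ and a lift $\tau$ of a generator of tame inertia. Let $W_P\subset W_E/P$ be the discrete group generated by $\sigma$, $\tau$ and $P_E/P$. By \cite[Theorem VIII.1.3]{FS} and its proof, $\Par_G$ is the union of the open and closed quasicompact substacks $\Par_G^P=Z^1(W_P,\hat G)_\Lambda/\hat G$.

For every $\ell$, the excursion operators decompose $\cC_G$ into a product indexed by $\pi_0\Par_G$ \cite[Section IX.5]{FS}. We write $\cC_G^U$ for the factor belonging to an open and closed substack $U$, and $\cC_G^P$ if $U=\Par_G^P$. Pullback along a map inducing an isomorphism of adjoint groups respects these decompositions \cite[Theorem IX.6.1]{FS}; that result holds for all $\ell$ when phrased with excursion algebras.

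\chapter{The stack of $L$-parameters}

In this chapter we organize the groups with a given adjoint group into a site, and show that a cover of groups gives a flat cover of stacks of $L$-parameters. This proves Proposition~\ref{prop:invariants}.

\section{Covers}

Fix an adjoint group $G_0$ over $E$ and a finite quotient $Q$ of $W_E$ through which the action on its based root datum factors. Let $\cR$ be the category of reductive groups $H$ over $E$ with an isomorphism $H_{\mathrm{ad}}\cong G_0$, such that $W_E$ acts on $\hat H$ through $Q$. Morphisms are homomorphisms over $G_0$. Let $\cR^\circ\subset\cR$ consist of the groups whose center is a torus.

\begin{definition}
A cover is a morphism $H\to H'$ in $\cR$ that is a closed immersion. Its cokernel is a torus $D$, and we write $\delta:H'\to D$ for the projection.
\end{definition}

Dually, $\hat{H'}\to\hat H$ is surjective with central kernel $\hat D$. We will use three elementary facts.

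First, covers have pushouts along any morphism $H\to J$, given by
\[
J\sqcup_HH'=(J\times Z(H'))/Z(H).
\]
This is a cover of $J$ with cokernel $D$, and its dual group is $\hat J\times_{\hat H}\hat{H'}$. In particular, a cover has a \v Cech conerve $H^{(\bullet)}$. Explicitly, $H^{(n)}=H'\times D^n$, and $H^{(\bullet)}$ is the cobar construction of $H'\to D\leftarrow1$.

Second, any cover of an object of $\cR^\circ$ is in $\cR^\circ$, as $Z(H')$ is an extension of $D$ by $Z(H)$.

Third, every $H$ has a cover in $\cR^\circ$. Indeed, embed $Z(H)$ into a torus $T$ whose character group is a free $\Z[Q]$-module, and take $(H\times T)/Z(H)$.

A covariant functor $F$ on $\cR$ is a \emph{sheaf} if $F(H)\cong\lim_\Delta F(H^{(\bullet)})$ for all covers. A contravariant functor is a \emph{cosheaf} if the dual condition holds.

\begin{lemma}\label{lem:kan}
A sheaf with values in a category with limits is the right Kan extension of its restriction to $\cR^\circ$.
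\end{lemma}

\begin{proof}
Choose a cover $H\to H'$ with $H'\in\cR^\circ$. The sheaf property for the covers $J\to J\sqcup_HH'$ gives
\[
\lim_{J\in\cR^\circ_{H/}}F(J)\cong\lim_{n\in\Delta}\ \lim_{J\in\cR^\circ_{H/}}F(J\sqcup_HH^{(n)}).
\]
The functor $\cR^\circ_{H/}\to\cR^\circ_{H^{(n)}/}$ given by pushout is a left adjoint, so precomposing with it does not change limits. Its target has the initial object $H^{(n)}$. Thus the inner limit is $F(H^{(n)})$, and the whole limit is $F(H)$.
\end{proof}

\section{Lifting of parameters}

Fix a cover $H\to H'$ with cokernel $D$, and put $X=X^\ast(\hat D)$.

\begin{proposition}\label{prop:torsor}
Let $\tilde U\subset Z^1(W_E,\hat H)$ be quasicompact, open and closed. For all sufficiently small $P$, its preimage $\tilde U'\subset Z^1(W_P,\hat{H'})$ is an fppf torsor over $\tilde U$ under the diagonalizable group $S=Z^1(W_P,\hat D)$.
\end{proposition}

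\begin{proof}
Two lifts of a cocycle differ by a unique point of $S$, so we have to show that lifts exist locally. Let $\varphi\in Z^1(W_P,\hat H)(R)$. Passing to a filtered colimit of fppf covers, we may assume that $R^\times$ is divisible and that $\hat{H'}(R)\to\hat H(R)$ is surjective. The obstruction to lifting $\varphi$ then lies in
\[
H^2(W_P,\Hom(X,R^\times))=\Hom(H_2(W_P,X),R^\times).
\]
So it suffices to prove that for any $P$ there is $P'\subset P$ such that $H_2(W_{P'},X)\to H_2(W_P,X)$ is zero.

The group $W_P$ is an extension of $\Z[\frac1p]\rtimes\Z$ by a finite $p$-group. It is therefore of type $FP_\infty$, and $H_2(W_P,X)$ is finitely generated. After inverting $p$, this group consists of the $\sigma$-invariants in $H_1(\Z[\frac1p],X_{P_E}[\frac1p])$. The latter is torsion-free, and $\sigma$ acts on it as $q^{\pm1}$ times an automorphism of finite order. So there are no invariants, and $H_2(W_P,X)$ is a finite $p$-group.

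Its Pontryagin dual is $H^2(W_P,M)$ with $M=\Hom(X,\Q_p/\Z_p)$. For finite $p$-primary coefficients, $\colim_PH^\ast(W_P,-)$ is the Galois cohomology of $E$, as one sees from the filtration by wild and tame inertia. Both theories commute with filtered colimits, so $\colim_PH^2(W_P,M)=H^2(E,M)$. This vanishes: in characteristic $p$ for reasons of cohomological dimension, and in characteristic $0$ because it is dual to $H^0(E,X\otimes\Z_p(1))=0$. Each finite group $H^2(W_P,M)$ thus dies at some smaller $P'$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariants}]
Choose a cover $G\to G'$ with $G'\in\cR^\circ$, and apply Proposition~\ref{prop:torsor} to $\tilde U=Z^1(W_E/P,\hat G)$. The actions of $S$ and $\hat{G'}$ on $\tilde U'$ commute, because $\hat D$ is central. Hence $\OO(\tilde U)=\OO(\tilde U')^S$ is a direct summand of $\OO(\tilde U')$ as a $\hat{G'}$-module. Both assertions hold for $\OO(\tilde U')$ by \cite[Theorem VIII.0.2]{FS}, and they pass to direct summands. Finally, a $\hat G$-module has the same cohomology over $\hat G$ and over $\hat{G'}$, as $\hat D$ is a torus.
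\end{proof}

Now base change to $\Lambda$ and consider
\[
u:U'=\tilde U'/\hat{H'}\to U=\tilde U/\hat H.
\]
The kernel $\hat D^{W_E}$ of the coboundary map $\partial:\hat D\to S$ acts trivially on $\tilde U'$. Therefore $\Perf(U')$ is the direct sum of weight spaces $\Perf(U')_\chi$, for $\chi\in X_{W_E}=\pi_0\Bun_D$.

\begin{proposition}\label{prop:weights}
The algebra $\cB=u_\ast\OO$ is a direct sum of line bundles $\mathcal L_a$, indexed by the characters $a$ of $S/\partial\hat D$, with $\mathcal L_0=\OO$. If $H'\in\cR^\circ$, then $u^\ast$ induces an equivalence
\[
\Mod_\cB(\Ind\Perf(U))\cong\Ind(\Perf(U')_0).
\]
\end{proposition}

\begin{proof}
Let $\Gamma=(\hat{H'}\times S)/\hat D$, where $\hat D$ is embedded by $d\mapsto(d,\partial d^{-1})$. This is an extension of $\hat H$ by $S$ acting on $\tilde U'$, so $U=\tilde U'/\Gamma$. The map $u$ comes from $\hat{H'}\to\Gamma$, which has kernel $\hat D^{W_E}$ and cokernel $S/\partial\hat D$. Both are diagonalizable, and the first claim follows.

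For $M_1,M_2\in\Perf(U)$ we get $\Hom(u^\ast M_1,u^\ast M_2)=\bigoplus_a\Hom(M_1,\mathcal L_a\otimes M_2)$. This is full faithfulness. By \cite[Theorems VIII.5.1, VIII.5.2]{FS}, $\Perf(U')$ is generated under cones and retracts by representations of $\hat{H'}$. Hence $\Perf(U')_0$ is generated by representations $V$ on which $\hat D$ acts by a character that is trivial on $\hat D^{W_E}$. Such a character is of the form $x\circ\partial$ for a character $x$ of $S$. Then $V\boxtimes x$ is a representation of $\Gamma$ extending $V$, so the vector bundle given by $V$ descends to $U$.
\end{proof}

\chapter{$\cD_\lis(\Bun_G)$}

The aim of this chapter is the following descent result, which holds over any $\Z_\ell$-algebra $\Lambda$.

\begin{theorem}\label{thm:cosheaf}
The functor $H\mapsto\cC_H$, with pullback as transition functors, is a cosheaf on $\cR$.
\end{theorem}

\section{Change of group}

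Fix a cover $H\to H'$ with cokernel $D$, so that $\Bun_H=\Bun_{H'}\times_{\Bun_D}\ast$. For an open pro-$p$ subgroup $K\subset D(E)$, put
\[
j:X_K=\Bun_{H'}\times_{\Bun_D}[\ast/\underline K]\to\Bun_{H'}.
\]
This is a separated \'etale map.

\begin{proof}[Proof of Theorem~\ref{thm:cosheaf}]
By the K\"unneth formula \cite[Proposition VII.7.10]{FS}, $\cC_{H^{(n)}}=\cC_{H'}\otimes\cC_D^{\otimes n}$. So $\cC_{H^{(\bullet)}}$ is the bar construction for $\cC_{H'}\otimes_{\cC_D}\cD(\Lambda)$, where $\cC_D$ has its usual tensor product. We have to show that this relative tensor product maps isomorphically to $\cC_H$. Now $\cD(\Lambda)=\colim_K\cD(K,\Lambda)$ under restriction to smaller subgroups, as one checks on compact objects. The theorem therefore follows from the next two lemmas.
\end{proof}

\begin{lemma}
The functor $\Phi:\cC_{H'}\otimes_{\cC_D}\cD(K,\Lambda)\to\cD_\lis(X_K,\Lambda)$ is an equivalence.
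\end{lemma}

\begin{proof}
The map $j_0:[\ast/\underline K]\to\Bun_D$ is separated and \'etale. By the projection formula, $(j_{0\natural},j_0^\ast)$ is an adjunction of $\cC_D$-linear colimit-preserving functors. Its unit has a $\cC_D$-linear retraction, since the diagonal of $j_0$ is an open and closed immersion. Tensoring with $\cC_{H'}$ gives an adjunction $(\alpha,\beta)$ between the source of $\Phi$ and $\cC_{H'}$, again with split unit. The unit of $(j_\natural,j^\ast)$ is split as well.

We have $\Phi\beta=j^\ast$. Base change and the projection formula \cite[Proposition VII.3.1]{FS} show that the induced map $j_\natural\Phi\to\alpha$ is an isomorphism. Hence $\Phi$ induces isomorphisms
\[
\Hom(t,\beta Y)=\Hom(\alpha t,Y)\cong\Hom(\Phi t,\Phi\beta Y).
\]
Every object of the source is a retract of some $\beta Y$, and every object of the target is a retract of some $j^\ast Y$. The lemma follows.
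\end{proof}

\begin{lemma}
Pullback induces an equivalence $\colim_K\cD_\lis(X_K,\Lambda)\cong\cC_H$.
\end{lemma}

\begin{proof}
For $b\in B(H)$, consider the chart $\tilde{\mathcal M}_b$ of \cite[Section V.3]{FS}. It is the same for $H$ and $H'$, as it parametrizes torsors under the same unipotent group. If $K'\subset H'_b(E)$ is open pro-$p$ with $\delta(K')\subset K$, we get a cohomologically smooth map
\[
g:\tilde{\mathcal M}_b/\underline{K'}\to X_K.
\]
By the proof of \cite[Proposition VII.7.2]{FS}, sections of a lisse complex over the source of $g$ agree with sections over $[\ast/\underline{K'}]$. Thus
\[
\Hom(g_\natural\Lambda,Y)=(Y_b)^{K'},
\]
where $Y_b$ is the stalk of $Y$ at $b$, with its smooth $K'$-action. So $g_\natural\Lambda$ is compact. These objects generate. Indeed, if all $Y_b$ vanish, then so do all stalks of $j_\natural Y$. Then $j_\natural Y=0$ by \cite[Proposition VII.7.4]{FS}, and hence $Y=0$.

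The transition functors take these generators to finite sums of generators. The subgroup $\delta(K')$ is open, since $H'_b\to D$ is smooth. After pulling back to $X_{\delta(K')}$, we may therefore assume $\delta(K')=K$. So the colimit is compactly generated by the images of those $g_\natural\Lambda$ with $\delta(K')=K$.

For such an object, the pullback to $X_{K_1}$, for $K_1\subset K$, is the generator attached to $K'\cap\delta^{-1}(K_1)$. The pullback to $\Bun_H$ is the generator $A^b_{K''}$ of \cite[Proposition VII.7.4]{FS}, where $K''=K'\cap H_b(E)$. The groups $K''$ are cofinal, so these pullbacks generate $\cC_H$. Finally, the maps from $g_\natural\Lambda$ to $Y$ in the colimit category are
\[
\colim_{K_1}(Y_b)^{K'\cap\delta^{-1}(K_1)}=(Y_b)^{K''}=\Hom(A^b_{K''},Y|_{\Bun_H}),
\]
by smoothness of $Y_b$. So the functor is fully faithful on compact generators and takes them to compact generators.
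\end{proof}

\section{Endomorphisms}

For $H\in\cR$, let $\cE(H)$ be the monoidal category of $\Lambda$-linear colimit-preserving natural endomorphisms of the diagram
\[
(\cR_{H/})^\op\ni J\mapsto\cC_J.
\]
Restriction of diagrams makes $\cE$ a covariant functor on $\cR$. Let $\cA$ be another functor from $\cR$ to monoidal categories. A natural transformation $\cA\to\cE$ is an action of $\cA(H)$ on $\cC_H$ for each $H$, together with coherent linear structures on all pullback functors. This is the meaning of Theorem~\ref{thm:main}(ii).

\begin{corollary}\label{cor:Esheaf}
The functor $\cE$ is a sheaf of monoidal categories.
\end{corollary}

\begin{proof}
The forgetful functor $\cR_{H^{(n)}/}\to\cR_{H/}$ has the left adjoint $J\mapsto J\sqcup_HH^{(n)}$. Hence left Kan extension of contravariant diagrams along it is precomposition with this adjoint. This gives
\[
\cE(H^{(n)})=\Nat\big(J\mapsto\cC_{J\sqcup_HH^{(n)}},\ J\mapsto\cC_J\big),
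\]
where $J$ runs through $\cR_{H/}$. The limit over $n$ becomes a colimit in the first argument. By Theorem~\ref{thm:cosheaf} for the covers $J\to J\sqcup_HH'$, this colimit is $J\mapsto\cC_J$.
\end{proof}

\chapter{The Hecke action}

We now recall the universal category generated by Hecke operators, and prove that its action on $\cC_H$ is natural in $H$.

\section{The category of Hecke operators}

Let $\mathrm{Fin}_{/BW_P}$ be the category of finite sets over $BW_P$. A morphism $I\to I'$ in it is a map of sets together with an element of $W_P^I$, and it induces a homomorphism $\hat H^{I'}\to\hat H^I$. This category has finite coproducts, so it is sifted. Define
\[
\cH_{H,P}=\colim_{I\in\mathrm{Fin}_{/BW_P}}\Perf(\ast/\hat H^I_\Lambda),
\]
taking the colimit in idempotent-complete $\Lambda$-linear stable symmetric monoidal categories. This is the category $\Perf(\mathrm{Map}^\Sigma)$ of \cite[Section X.3]{FS}. We use the following facts from \cite[Propositions X.3.1, X.3.4, Theorems VIII.5.1, VIII.5.2]{FS}.
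\begin{enumerate}
\item[(a)] A monoidal functor $\cH_{H,P}\to\mathcal M$ is the same as a family of exact $\Rep(Q^I)$-linear monoidal functors $\Rep((\hat H\rtimes Q)^I)\to\mathcal M^{BW_P^I}$, functorial in $I$. (This is stated for endofunctor categories $\mathcal M$; the proof applies to any idempotent-complete $\Lambda$-linear stable monoidal category.)
\item[(b)] In $\cH_{H,P}$ one has $\pi_0\End(1)=\Exc(W_P,\hat H)\otimes\Lambda$.
\item[(c)] The evaluation functor $\cH_{H,P}\to\Perf(\Par_H^P)$ is an equivalence if $\ell$ does not divide $|\pi_0Z(H)|$, or if $\ell\in\Lambda^\times$.
\end{enumerate}
The functor in (c) is natural in $H$ and $P$. Recall also that the map from the excursion algebra to the invariant functions is a universal homeomorphism \cite[Section VIII.3]{FS}.

\begin{lemma}\label{lem:factor}
For $P'\subset P$, the functor $\cH_{H,P'}\to\cH_{H,P}$ is the projection onto the direct factor defined by the idempotent $e$ of $\Par_H^P\subset\Par_H^{P'}$.
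\end{lemma}

\begin{proof}
The order of $\overline P=P/P'$ is invertible in $\Lambda$, so $\mathcal M^{BW_P^I}\to\mathcal M^{BW_{P'}^I}$ is fully faithful. By (a), $\cH_{H,P'}\to\cH_{H,P}$ is then an epimorphism, universal for the property that $\overline P$ acts trivially on all representations $V$. It sends $e$ to $1$. So it remains to see that $\overline P$ acts trivially on $V$ in $e\cH_{H,P'}$.

Consider the idempotent $\epsilon=1-|\overline P|^{-1}\sum_{\gamma\in\overline P}\gamma$ on $V$. It is the image of an invariant matrix-valued function on $\hat H^{\overline P}$, so it satisfies its characteristic polynomial. The nonleading coefficients of this polynomial are excursion operators that vanish on $\Par_H^P$. They are thus nilpotent after multiplication by $e$. Hence $e\epsilon$ is a nilpotent idempotent, so it is zero.
\end{proof}

Put $\cH_H=\lim_P\cH_{H,P}$, which has each $\cH_{H,P}$ as a direct factor. As in the passage from Theorem X.0.1 to Theorem X.0.2 of \cite{FS}, the Hecke action on $\cC_H^\omega$ is the same as an action of $\cH_H$ that factors over $\cH_{H,P}$ on $(\cC_H^P)^\omega$.

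\section{Functoriality}

\begin{proposition}\label{prop:hecke}
The Hecke actions extend to a natural transformation $\cH\to\cE$ of functors from $\cR$ to $\Lambda$-linear monoidal categories.
\end{proposition}

The point to be addressed is that pushforward along $\Hck_H\to\Hck_{H'}$ is not monoidal, because the two groupoids have different stacks of objects. We replace them by groupoids that all have the same objects.

\begin{proof}
\emph{Convolution.} On solid sheaves, $f^\ast$ and $f_\natural$ satisfy base change and the projection formula for all maps of small v-stacks \cite[Proposition VII.3.1]{FS}. So $\cD_\blacksquare$ extends to a lax symmetric monoidal functor on correspondences \cite[Section 3.3]{HeM}.

Let $\cK$ be a groupoid in small v-stacks over a base $T$, with stack of objects $Y_0$. Then $\cK$ is an algebra in correspondences over $T$. Any $Y\to Y_0$ with a $\cK$-action is a module, through
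\[
\cK\times_TY\leftarrow\cK\times_{Y_0}Y\to Y.
\]
An equivariant map $Y\to Y'$, read backwards, is a map of modules. Indeed, it forms a cartesian square with the action maps, since $\cK$ is a groupoid. A homomorphism $\cK\to\cK'$ that is the identity on $Y_0$, read forwards, is a map of algebras, and it is compatible with restriction of actions. All these structures are given by iterated fibre products, so they are coherent and commute with base change in $T$.

Thus $\cD_\blacksquare(\cK)$ acts on any diagram of categories $\cD_\blacksquare(Y)$ formed by pullback along equivariant maps. This action is natural for $\natural$-pushforward in $\cK$ and for pullback in $T$.

\emph{The groupoids.} Let $I$ be a finite set, and take $T=\Div^I$ and $Y_0=\Bun_{G_0}\times\Div^I$. The global Hecke stack $\Hck^I_{G_0}$ is a groupoid over $Y_0$. The Beilinson--Drinfeld Grassmannian $\Gr^I_{H_\ab}$ is a commutative group over $\Div^I$. The map $\pi_1(H)\to\pi_1(G_0)\times X_\ast(H_\ab)$ is injective. Let
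\[
\cK_H^I\subset\Hck^I_{G_0}\times_{\Div^I}\Gr^I_{H_\ab}
\]
be the subgroupoid on which, at every geometric point and every leg, the invariant of the modification lies in $\pi_1(H)$. This is functorial in $H$. A map $I\to I'$ gives a homomorphism $\cK_H^I\times_{\Div^I}\Div^{I'}\to\cK_H^{I'}$.

There is an evident map of groupoids $\Hck_H^I\to\cK_H^I$. We claim that it identifies $\Hck_H^I$ with the pullback of $\cK_H^I$ along $\Bun_H\times\Div^I\to Y_0$. Locally on $\Bun_H\times\Div^I$, this says that $\Gr_H^I$ maps isomorphically to the corresponding subfunctor of $\Gr^I_{G_0}\times_{\Div^I}\Gr^I_{H_\ab}$. This map is proper over bounded subsets. It is bijective on geometric points by the Iwasawa decomposition, because the Borel subgroups of $H$ and $G_0$ have the same unipotent radical. So it is an isomorphism by \cite[Lemma 12.5]{Sch}.

The claim says that $\cK_H^I$ acts on $\Bun_H\times\Div^I$, with action groupoid $\Hck^I_H$. Via $\cK^I_H\to\cK^I_J$, it acts on the whole diagram $J\mapsto\Bun_J\times\Div^I$ indexed by $\cR_{H/}$.

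\emph{The kernels.} For a morphism $H\to J$, pushforward along $\Gr_H^I\to\Gr_J^I$ corresponds under geometric Satake to restriction along $\hat J\to\hat H$, functorially in $I$; see the proofs of \cite[Theorems VI.11.1, IX.6.1]{FS}. This pushforward commutes with convolution and with the fibre functors. So the identifications are compatible with composition.

Taking $J=G_0\times H_\ab$ shows that the Satake sheaves on $\Gr_H^I$ are $L^+G_0$-equivariant. Forgetting equivariance is fully faithful on perverse sheaves \cite[Proposition VI.7.2]{FS}, so the above isomorphisms descend to $L^+G_0\backslash\Gr^I_H$. Now pull back to $\cK_H^I$ and apply the embedding $A\mapsto\mathbb D(A)^\vee$ into solid sheaves. This embedding turns proper pushforward into $\natural$-pushforward \cite[Proposition VII.4.3]{FS}. We obtain exact monoidal functors
\[
\Rep_{\Z_\ell[\sqrt q]}((\hat H\rtimes Q)^I)\to\cD_\blacksquare(\cK_H^I,\Z_\ell[\sqrt q]).
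\]
There are no negative Ext groups between objects in the image, by \cite[Proposition VI.7.2]{FS} and v-descent. These objects thus span an ordinary monoidal category, and the compatibilities just listed make the functors natural in $(H,I)$. We extend scalars to $\Lambda$ as in \cite[Section IX.2]{FS}. The resulting action on $\cD_\blacksquare(\Bun_J\times\Div^I,\Lambda)$ is the Hecke action of $J$, restricted along $\hat J\to\hat H$.

\emph{Passage to lisse sheaves.} Let $T_P=[\Spd\hat{\overline E}/\underline P]$, a $W_E/P$-torsor over $\Div^1$. Base change everything along $T_P^I\to\Div^I$. This trivializes the $Q^I$-torsor, so $\Perf(\ast/\hat H^I_\Lambda)$ now acts, naturally in $I\in\mathrm{Fin}_{/BW_P}$.

The pullback functor $\cC_J^P\to\cD_\blacksquare(\Bun_J\times T_P^I,\Lambda)$ is fully faithful, by \cite[Proposition VII.2.6]{FS} and the vanishing of the higher $\Lambda$-homology of $P^I$. Its image is stable under Hecke operators by \cite[Corollary IX.2.3, Section IX.5]{FS}. It is also preserved by pullback in $J$. The transition functors in $I$ restrict to the identity of $\cC_J^P$.

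Taking the colimit over $I$ gives an action of $\cH_{H,P}$ on the diagram $J\mapsto\cC_J^P$, natural in $H$. For $P'\subset P$, base change along $T_{P'}\to T_P$ makes these actions compatible with the inclusions $\cC_J^P\subset\cC_J^{P'}$. As $\cC_J=\colim_P\cC_J^P$, we get $\cH_H\to\cE(H)$, naturally in $H$.
\end{proof}

\chapter{The spectral action}

All the ingredients for Theorem~\ref{thm:main} are now available. After proving it, we show that its analogue for abstract categories fails.

\section{Construction}

Put $\cA_H=\Perf(\Par_H)=\lim_P\Perf(\Par_H^P)$. Evaluation gives a natural transformation $\cH\to\cA$.

\begin{theorem}\label{thm:precise}
The anima of factorizations of $\cH\to\cE$ as $\cH\to\cA\to\cE$, in functors from $\cR$ to $\Lambda$-linear monoidal categories, is contractible.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:Esheaf} and Lemma~\ref{lem:kan}, $\cE$ is right Kan extended from $\cR^\circ$. So maps from any functor to $\cE$ are the same as maps between the restrictions to $\cR^\circ$. On $\cR^\circ$, the map $\cH\to\cA$ is an equivalence by (c).
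\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $G_0=G_{\mathrm{ad}}$ and $Q$ large enough that $G\in\cR$. Theorem~\ref{thm:precise} gives an action of $\Perf(\Par_G)$ on $\cC_G$ satisfying (i) and (ii). By its uniqueness, the action does not change when $Q$ is enlarged.

Perfect complexes are dualizable, so they act by functors with colimit-preserving right adjoints. Hence they preserve compact objects. The idempotent of $\Par_G^P$ comes from $\cH_G$ by Lemma~\ref{lem:factor}, and it acts as the projection onto $\cC_G^P$. Every compact object lies in some $\cC_G^P$, so the action is compactly supported. In the cases covered by \cite{FS}, the functor $\cH_G\to\cA_G$ is an equivalence, so the action is determined by (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:center}]
For an arbitrary $\Z_\ell[\sqrt q]$-algebra $\Lambda$, run the same argument with $\cH$ and $\cA$ formed over $\Z_\ell$, acting by $\Lambda$-linear functors. The endomorphisms of the unit object give an action of $\OO(Z^1(W_P,\hat G))^{\hat G}\otimes\Lambda$ on $\cC_G^P$, compatibly in $P$. By Proposition~\ref{prop:invariants}, the limit of these algebras is $\mathcal Z^{\mathrm{spec}}(G,\Lambda)$. The action extends the excursion operators by (b). It commutes with Hecke operators because $\cA_G$ is symmetric monoidal.
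\end{proof}

\section{Excursion operators}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
If $\ell$ does not divide $n=|\pi_0Z(G)|$, the map is an isomorphism by \cite[Theorem VIII.3.6]{FS}. Assume that $\ell$ divides $n$.

Choose a central isogeny $\tilde G\to\hat G$ such that $\tilde G_\der$ is simply connected and the kernel $\mu$ lies in $\tilde G_\der$. Then $\mu$ has order $n$. For a point $(s,t)=(\varphi(\sigma),\varphi(\tau))$ of $Z^1(W,\hat G)$, choose local lifts to $\tilde G$ and put
\[
z(\varphi)=\tilde s^{-1}\tilde t\,\tilde s\,\tilde t^{-q}\in\mu.
\]
As $n$ divides $q-1$, this does not depend on the lifts. We obtain a $\hat G$-invariant map $z:Z^1(W,\hat G)\to\mu$. Let $R=\Z_\ell[\mu_{2\ell}]$. Choose $\zeta\in\mu(R)$ of order $\ell$, and a character $\omega$ of $\mu$ with $\omega(\zeta)\neq1$. We will show that $\omega\circ z$ is not an excursion operator.

By Lemma~\ref{lem:levi} below, there is a subgroup $\SL_\ell^r\subset\tilde G$ containing $\zeta=(\zeta_1,\ldots,\zeta_r)$, where each $\zeta_i$ is a scalar of order $\ell$. Choose $s_i,t_i\in\SL_\ell(R)$ with $s_i^{-1}t_is_i=\zeta_it_i$, as follows. For odd $\ell$, take $t_i=\mathrm{diag}(1,\zeta_i,\ldots,\zeta_i^{\ell-1})$ and for $s_i$ a cyclic permutation matrix. For $\ell=2$, take the standard generators of the quaternion group, the same for all $i$. In both cases $t_i^q=t_i$. So the images of $(s_i)_i$ and $(t_i)_i$ in $\hat G(R)$ define a parameter $\varphi$ with $z(\varphi)=\zeta$. The trivial parameter has $z=1$.

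Let $m=\ell$ for odd $\ell$, and $m=4$ for $\ell=2$. Then $\omega(\zeta)\not\equiv1$ modulo $mR$. It therefore suffices to show that
\[
F(\varphi(\gamma_1),\ldots,\varphi(\gamma_k))\equiv F(1,\ldots,1)\pmod{mR}
\]
for all $F\in\OO(\hat G^k)^{\hat G}$ and all $\gamma_1,\ldots,\gamma_k\in W$. By Donkin's theorem \cite{Don}, the invariants of $\SL_\ell^k$ under simultaneous conjugation are generated over $\Z_\ell$ by the coefficients of the characteristic polynomials of words in the $k$ matrices.

Let $\ell$ be odd, and pull $F$ back to $(\SL_\ell^r)^k$. It becomes a polynomial in such coefficients, taken in the $r$ factors. Every element of the group generated by $s_i$ and $t_i$ has characteristic polynomial $x^\ell-1$ or $(x-\zeta_i^j)^\ell$. All of these are congruent to $(x-1)^\ell$ modulo $\ell$, which proves the congruence.

Let $\ell=2$, and pull $F$ back along the diagonal map $\SL_2\to\SL_2^r\to\hat G$. The result is unchanged when one argument is multiplied by $-1$. So it is a linear combination of products of traces of words, each product having even total degree in every variable. Traces in the quaternion group are $0$ or $\pm2$. A product of two or more traces thus vanishes modulo $4$ at both points. A single word of even degree in every variable takes the value $\pm1$, so its trace is $2$ modulo $4$ at both points. This proves the congruence again.

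For the last assertion, take $\Lambda=\OO_L$ and let $\cH_{G,P_E}$ act on itself. Suppose that these Hecke operators come from an action of $\Perf(Z^1(W,\hat G)_\Lambda/\hat G)$. Acting on the unit object and using (b), we get a $\Lambda$-algebra map
\[
\rho:\OO(Z^1(W,\hat G)_\Lambda)^{\hat G}\to\Exc(W,\hat G)\otimes\Lambda
\]
with $\rho\iota=\mathrm{id}$, where $\iota$ is the natural map in the other direction. Now $\iota[\frac1\ell]$ is an isomorphism and the target of $\iota$ is torsion-free. Hence $\iota\rho=\mathrm{id}$, and $\iota$ is surjective. This contradicts the first part, as $\Lambda$ is faithfully flat over $\Z_\ell$.
\end{proof}

We used the following fact, cf.~\cite{BFM}.

\begin{lemma}\label{lem:levi}
Let $\zeta$ be a central element of prime order $\ell$ in a split simply connected group over a flat $\Z_\ell$-algebra that is a domain. Then there is a Levi subgroup whose derived group is $\SL_\ell^r$ and contains $\zeta$, with $\zeta$ generating the center of each factor.
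\end{lemma}

\begin{proof}
The element $\zeta$ is given by a coweight $\lambda$ of order $\ell$ modulo the coroot lattice. Expand $\lambda$ in simple coroots and discard the terms with integral coefficient. The remaining simple coroots define a Levi subgroup. Its derived group is simply connected and contains $\zeta$. In each simple factor we get a coweight all of whose coefficients are nonintegral. The tables of fundamental weights show that this only happens in type $A_{k-1}$, for a generator of the center. Then $k=\ell$.
\end{proof}

\chapter{The categorical conjecture}

It remains to prove Theorem~\ref{thm:cat}. The main step is to describe part of $\cC_{G'}$ as a category of modules in $\cC_G$, in parallel with Proposition~\ref{prop:weights}.

\section{Monadicity}

Let $f:G\to G'$ be a cover with cokernel $D$ and $G'\in\cR^\circ$. Let $u:U'\to U$ and $\cB=\bigoplus_a\mathcal L_a$ be as in Proposition~\ref{prop:weights}. Every quasicompact substack of $\Par_G$, resp.~of $\Par_{G'}$, lies in such a $U$, resp.~$U'$. So it suffices to compare the conjectures for $U$ and $U'$.

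Write $\cC=\cC_G^U$ and $\cC'=\cC_{G'}^{U'}$. The map $\Bun_{G'}\to\Bun_D$ decomposes $\cC'$ into pieces $\cC'_\chi$ indexed by $\chi\in\pi_0\Bun_D$. If $\hat D$ acts on $V\in\Rep(\hat{G'})$ by a character $\lambda$, then the Hecke operator of $V$ modifies the associated $D$-bundle by $\lambda$. Such $V$ generate $\Perf(U')$. So, with the appropriate sign convention, $\Perf(U')_\chi$ takes $\cC'_{\chi'}$ to $\cC'_{\chi+\chi'}$.

\begin{proposition}\label{prop:monadic}
The functor $f^\ast:\cC'_0\to\cC$ lifts to an $\Ind(\Perf(U')_0)$-linear equivalence
\[
\cC'_0\cong\Mod_\cB(\cC).
\]
\end{proposition}

\begin{proof}
For $J\in\cR_{G/}$ put $J'=J\sqcup_GG'$. Let $\mathcal M(J)$ be the factor of $\cC_J$ lying over $U$. Let $\mathcal N(J)$ be the factor of $\cC_{J'}$ lying over $U'$ and over the neutral component of $\Bun_D$, where $D=J'/J$. Both are cosheaves in $J$, by Theorem~\ref{thm:cosheaf}.

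The category $\mathcal N(J)$ is a module over $\Mod_\cB(\Ind\Perf(U))$, and pullback $\mathcal N(J)\to\mathcal M(J)$ is $\Perf(U)$-linear. So pullback lifts to a functor
\[
\theta_J:\mathcal N(J)\to\Mod_\cB(\mathcal M(J)),
\]
naturally in $J$. The target is a cosheaf as well, since $\Mod_\cB(-)$ is a base change. To prove that $\theta_G$ is an equivalence, it is thus enough to treat $J=G^{(n)}$.

In this case $J\to J'$ is the inclusion $J\to J\times D$. The preimage of $U'$ is an open and closed substack $\mathcal V\subset\Par_J\times\Par_D$, and $\cB$ pulls back to the direct image of $\OO_{\mathcal V}$ on $\Par_J$. We work over one connected component of $\Par_J$ at a time. There $\mathcal V$ is quasicompact. So it lies over the locus in $\Par_D$ of characters trivial on some open pro-$p$ subgroup $K\subset D(E)$.

Put $A=D(E)/K$. By \cite[Propositions IX.6.2, IX.6.4, IX.6.5]{FS}, the ring of functions on this locus is $\Lambda[A]$, and it acts on
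\[
\cC_J\otimes\cD(A,\Lambda)\subset\cC_{J\times D}
\]
in the tautological way. Hence $\theta_J$ is the direct factor, cut out by the idempotent of $\mathcal V$, of a functor $\cC_J\otimes\cD(A,\Lambda)\to\Mod_{\Lambda[A]}(\cC_J)$ lifting the forgetful functor. Both sides are monadic over $\cC_J$, with monad $\Lambda[A]\otimes-$. The induced map of monads is the identity on each summand indexed by $a\in A$. So this functor is an equivalence.
\end{proof}

In particular, $f^\ast:\cC'_0\to\cC$ has a left adjoint $f_!$, with
\[
f^\ast f_!Y=\cB\ast Y=\bigoplus_a\mathcal L_a\ast Y.
\]
The unit $Y\to f^\ast f_!Y$ is split. Hence $\Hom(Y,-)$ is a retract of $\Hom(f_!Y,f_!-)$, and $Y$ is compact if and only if $f_!Y$ is.

Assume now that $G$ is quasisplit, and let $\cW\in\cC$ and $\cW'\in\cC'_0$ be the components of the two Whittaker sheaves.

\begin{lemma}\label{lem:whittaker}
One has $f_!\cW\cong\cW'$.
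\end{lemma}

\begin{proof}
For $Y\in\cC'_0$, let $Y_1\in\cD(G'(E),\Lambda)$ be its restriction to the open stratum of the trivial bundle. Integration over $G'(E)/G(E)$ gives a natural map
\[
\Hom_{G(E)}(V,Y_1)\to\Hom_{G'(E)}(\cInd_{G(E)}^{G'(E)}V,Y_1)
\]
for $V\in\cD(G(E),\Lambda)$. By transitivity of compact induction, it suffices to show that this is always an isomorphism.

Both sides turn colimits in $V$ into limits. So we may take $V=\cInd_K^{G(E)}\Lambda$, where $K$ is the intersection of $G(E)$ with an open pro-$p$ subgroup $K_0\subset G'(E)$. Choose open subgroups $K_0\supset K_1\supset\cdots$ with intersection $K$. Averaging gives decompositions $Y_1^{K_n}=F_0(Y)\oplus\cdots\oplus F_n(Y)$. Up to units, our map is
\[
\bigoplus_nF_n(Y)\to\prod_nF_n(Y).
\]
The left side is corepresented on $\cC'_0$ by $f_!$ of the component of $V$ in $\cC$. The identity of this object lies in finitely many summands. By Yoneda's lemma, $F_n=0$ for large $n$.
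\end{proof}

\section{Descent of the conjecture}

We recall two standard facts about the quasicompact stacks $U$ and $U'$, on which every coherent sheaf is a quotient of a vector bundle. First, the functor $F\mapsto\Hom(-,F)$ embeds the bounded below quasicoherent complexes fully faithfully into $\Ind\Perf$. This is how $\Coh_\Nilp$ is viewed in Conjecture~\ref{conj:cat}. Second, these complexes embed into $\Ind\Coh$ in the same way. Both embeddings commute with $u_\ast$, with tensoring by perfect complexes, and with uniformly bounded direct sums. For infinite $L$, statements about coherent complexes are checked over a finite subextension.

\begin{lemma}\label{lem:nilp}
An object $F\in\Ind\Perf(U)$ lies in $\Coh_\Nilp(U)$ if and only if $u^\ast F$ lies in $\Coh_\Nilp(U')$.
\end{lemma}

\begin{proof}
The embedding of bounded complexes commutes with $u^\ast$. Indeed, by Proposition~\ref{prop:weights} this can be checked after applying $u_\ast$, where it is the compatibility with $\bigoplus_a\mathcal L_a\otimes-$. If $u^\ast F$ is coherent, then $F$ is a retract of the bounded complex $u_\ast u^\ast F$. So $F$ is a bounded quasicoherent complex, and it is coherent by flat descent.

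For singular supports, use the affine charts $\tilde U'\to\tilde U$, with coordinate rings $R\to R'$. This map is a flat local complete intersection, being an $S$-torsor. We have $\Ext_{R'}^\ast(u^\ast F,u^\ast F)=\Ext^\ast_R(F,F)\otimes_RR'$. The operators defining singular support \cite[Section VIII.2]{FS} act on this through the surjection
\[
H^1(\mathbb L_{R'/\Lambda}^\vee)\to H^1(\mathbb L_{R/\Lambda}^\vee)\otimes_RR'.
\]
Thus the singular support of $u^\ast F$ is the pullback of that of $F$, embedded via $\hat{\mathfrak g}^\ast\subset\hat{\mathfrak g}'^\ast$; compare \cite{AG}. The nilpotent cone consists of the orbits whose closure contains $0$. So the nilpotent cone of $\hat{\mathfrak g}'^\ast$ meets $\hat{\mathfrak g}^\ast$ exactly in the nilpotent cone of $\hat{\mathfrak g}^\ast$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
By Lemma~\ref{lem:whittaker}, $\cW$ is compact if and only if $\cW'$ is, so we may assume that both are. The right adjoints $c$ and $c'$ then preserve colimits and are linear. Moreover, $c'$ takes $\cC'_\chi$ to objects of weight $\chi$.

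By Propositions~\ref{prop:weights} and~\ref{prop:monadic} and Lemma~\ref{lem:whittaker}, the functor $-\ast\cW'$ in weight $0$ is obtained from $-\ast\cW$ by passing to $\cB$-modules. The same then holds for the right adjoints, and so
\begin{equation}\label{eq:bc}
c'f_!\cong u^\ast c.
\end{equation}
For compact $Y_1,Y_2\in\cC$, the map induced by $c'$ on $\Hom(f_!Y_1,f_!Y_2)$ is identified with
\begin{equation}\label{eq:hom}
\Hom(Y_1,\cB\ast Y_2)\to\Hom(cY_1,\cB\otimes cY_2).
\end{equation}

(i) Assume the conjecture for $U'$. By \eqref{eq:bc} and Lemma~\ref{lem:nilp}, $c$ takes $\cC^\omega$ into $\Coh_\Nilp(U)$. The map \eqref{eq:hom} is an isomorphism, and it has $\Hom(Y_1,Y_2)\to\Hom(cY_1,cY_2)$ as a retract. So $c$ is fully faithful on $\cC^\omega$, and $c(\cC^\omega)$ is a thick subcategory.

Let $F\in\Coh_\Nilp(U)$. Then $u^\ast F=c'(Y')$ for a compact $Y'\in\cC'_0$. By Proposition~\ref{prop:monadic}, $Y'$ lies in the thick subcategory generated by $f_!(\cC^\omega)$. Now $F$ is a retract of $u_\ast u^\ast F$. Hence $F$ lies in the thick subcategory generated by the bounded complexes
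\[
\cB\otimes c(Y)=\bigoplus_ac(\mathcal L_a\ast Y),\qquad Y\in\cC^\omega.
\]
So in $\Ind\Coh(U)$, the compact object $F$ lies in the subcategory generated under colimits by $c(\cC^\omega)$. It follows that $F\in c(\cC^\omega)$.

(ii) Let $\Lambda=L$, so that nilpotence of the singular support is automatic \cite[Section VIII.2]{FS}. Assume the conjecture for $U$. Both sides of \eqref{eq:hom} commute with the sum $\cB=\bigoplus_a\mathcal L_a$, so \eqref{eq:hom} is an isomorphism. Thus $c'$ is fully faithful on $(\cC'_0)^\omega$. By \eqref{eq:bc}, its image is the thick subcategory generated by $u^\ast\Coh(U)$.

This is all of $\Coh(U')_0$. To see it, let $A$ be the character group of $S/\partial\hat D$. Then $\cB\otimes\cB=\cB\otimes L[A]$, and the multiplication map is induced by the augmentation of $L[A]$. As $L[A]$ is regular, the bimodule $\cB$ lies in the thick subcategory generated by $\cB\otimes\cB$. So any $F'\in\Coh(U')_0$ lies in the thick subcategory generated by $u^\ast u_\ast F'$. The bounded complex $u_\ast F'$ is a colimit of coherent complexes, and we conclude by compactness of $F'$ in $\Ind\Coh(U')$.

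For a general weight $\chi$, choose a nonzero representation $V$ of $\hat{G'}$ of that weight. In characteristic $0$, the unit is a retract of $V\otimes V^\vee$. Hence, on both sides, every object of weight $\chi$ is a retract of $V$ applied to an object of weight $0$. As $c'$ commutes with $V$ and with its adjoint $V^\vee$, it is an equivalence in weight $\chi$ as well.

Finally, $G_\der\to G'$ is also a cover. So the conjectures for $G_\der$, $G'$ and $G$ are all equivalent.
\end{proof}

\begin{remark}\label{rem:compact}
The first condition in Conjecture~\ref{conj:cat} follows from the second. One uses that the components $\cW_n$ of given depth of $\cInd_{N(E)}^{G(E)}\psi$ are finitely generated and projective; see \cite{BH,CS} in characteristic $0$ and \cite{DHKM} in general.

Indeed, write $\OO_U=c(Y_0)$ with $Y_0$ compact. By full faithfulness, the adjoint map $\cW^U\to Y_0$ induces an isomorphism $\Hom(Y_0,Y)\cong\Hom(\cW^U,Y)$ for all compact $Y$. So each projection $\cW^U\to\cW^U_n$ factors over $Y_0$. The restriction of $Y_0$ to the stratum of the trivial bundle is compact, hence of bounded depth. Therefore $\cW^U_n=0$ for almost all $n$, and $\cW^U$ is compact.
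\end{remark}

\end{document}
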